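\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\clh}{\mathcal{H}}
\newcommand{\clm}{\mathcal{M}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pf}{\noindent\textsf{Proof.} }
\newtheorem{Theorem}{\sc Theorem}[section]
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\newtheorem{Proposition}[Theorem]{\sc Proposition}
\newtheorem{Definition}[Theorem]{\sc Definition}

\begin{document}

\title[Rational Dilation in Two Variables]{Rational Dilation on Linearly Convex Sets in Two Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rational dilation holds on the closed bidisc, by a theorem of And\^o, and on the symmetrized bidisc, by a theorem of Agler and Young. We prove a converse. Let $X\subset\C^2$ be a decreasing intersection of strongly linearly convex domains; convex bodies and the symmetrized bidisc are examples. If rational dilation holds on $X$, then every component of the interior of $X$ is biholomorphic to the bidisc or to
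\[G_K=\{(\beta+\bar\beta p,p):\beta\in K,\ |p|<1\}\]
for a bounded convex domain $K\subset\C$. All of these domains occur, and the symmetrized bidisc is the case in which $K$ is a disc.

The proof rests on a new obstruction. Rational dilation forces the Carath\'eodory metric to be attained by functions which restrict to Blaschke products of degree at most two on complex geodesics in all extreme directions. This places the domain in a real rational surface, where it is identified by intersection theory.
\end{abstract}

\maketitle

\section{Introduction}

A compact set $X\subset\C^n$ is a \textit{spectral set} for a commuting tuple $T$ of Hilbert space operators if it contains the joint spectrum of $T$ and $\|g(T)\|\le\sup_X|g|$ for all rational $g$ with poles off $X$. One says that \textit{rational dilation holds on $X$} if every such tuple dilates to a commuting normal tuple with spectrum in $\partial X$. By Arveson's theorem \cite{Ar}, this means that the inequality for scalar functions always implies the inequality for matrix-valued functions. The rational dilation problem asks for which sets this happens.

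In one variable the answer is positive for the disc and the annulus \cite{A1}, and negative for triply connected domains \cite{DM}. It is negative for the tridisc \cite{Pa} and, by recent work of Mandal and Ray \cite{MR}, for the tetrablock. In two variables there are two celebrated positive results. One is And\^o's theorem for the bidisc \cite{An}. The other is the theorem of Agler and Young \cite{AY1,AY2} for the symmetrized bidisc
\[\Gamma=\{(z_1+z_2,z_1z_2):|z_1|,|z_2|\le1\}.\]
Bhattacharyya, Pal and Shyam Roy \cite{BPR} and Sarkar \cite{S} made the second dilation explicit: it lives on the dilation space of a single contraction, and is governed by one operator whose numerical range lies in a disc.

The standard negative results in two variables concern unit balls of norms and use the square-zero pairs of Parrott; see \cite{Pau,MPV,GMMR}. That method has a limited reach. Ray \cite{R} has found a continuum of norms for which no such pair at the origin is a counterexample.

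In this paper we classify, up to biholomorphism of the interior, the sets with rational dilation in a class which contains both positive examples. The class is that of Lempert theory: decreasing intersections of strongly linearly convex domains in $\C^2$. No smoothness or symmetry of the set itself is assumed. For a bounded convex domain $K\subset\C$ containing $0$, put
\[G_K=\{(\beta+\bar\beta p,p):\beta\in K,\ p\in\D\},\qquad\Gamma_K=\overline{G_K}.\]
Thus $\Gamma_\D=\Gamma$ \cite{AY3}. Our main result, Theorem \ref{main}, states that \textit{if rational dilation holds on a set of this class, then each component of its interior is biholomorphic to $\D^2$ or to some $G_K$.}

Conversely, rational dilation holds on every $\Gamma_K$. This direction is a direct adaptation of \cite{BPR,S}, with $K$ in place of the disc, and we include it to show that the list is exact. The contribution of the paper is the necessity. We do not treat compact sets outside the class.

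The idea of studying the Carath\'eodory metric through dilations of extremal $2\times2$ matrices is due to Agler \cite{A2}. We couple several such matrices and show that their dilations can be subtracted off. The surfaces (\ref{bi}) which arise in one step of the proof were met, in connection with norm-preserving extension, by Kosi\'nski and Zwonek \cite{KZ} and by Kosi\'nski and McCarthy \cite{KM}.

The paper is arranged as follows.

In Section 2 we collect what we need from Lempert theory.

In Section 3 we show that a dilation of an extremal $2\times2$ representation contains the Hardy space of the corresponding geodesic.

In Section 4 we deduce the degree two obstruction.

In Section 5 we characterize the domains $G_K$ and treat polyhedral metrics.

In Section 6 we treat all other metrics.

In Section 7 we prove the classification and its converse, and Section 8 contains some final remarks.

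\section{Preliminaries}

For $h,z\in\C^2$ we write $h\cdot z=h_1z_1+h_2z_2$. By a \textit{strongly linearly convex domain} we mean a bounded domain $D\subset\C^2$ with real-analytic boundary whose defining function has positive definite real Hessian on each complex tangent line. Such a domain is simply connected, pseudoconvex and Runge, and every point outside $D$ lies on a complex line which misses $D$; see \cite[Chapter 2]{APS}. We use the following form of Lempert's theorem \cite{L,KW}.

\begin{Theorem}\label{lempert}\textsf{(Lempert)}
Let $D$ be strongly linearly convex. The Carath\'eodory and Kobayashi metrics of $D$ coincide and are smooth off the zero section. Any two points, and any unit tangent vector, lie on a holomorphic disc $\vp:\D\to D$ with the following property. The map $\vp$ extends holomorphically past $\overline\D$, and there is a holomorphic $\tilde\vp:\overline\D\to\C^2$ such that, for each $z\in D$, the function $\tilde\vp(\la)\cdot(z-\vp(\la))$ has exactly one zero in $\overline\D$, counting multiplicity. This zero lies in $\D$ and, as a function of $z$, is a holomorphic left inverse of $\vp$.
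\end{Theorem}

\begin{Definition}
A compact set $X\subset\C^2$ is a \textit{Lempert compactum} if $X=\bigcap_jD_j$ for strongly linearly convex domains $D_1\Supset D_2\Supset\cdots$.
\end{Definition}

Compact convex sets are Lempert compacta. So is $\Gamma$, by a theorem of Pflug and Zwonek \cite{PZ}, and so is each $\Gamma_K$ (Proposition \ref{member}).

Until Section 7, $X$ is a Lempert compactum and $\Omega$ is a component of its interior. Let $A$ be the closure of the polynomials in $C(X)$. Since $X$ is polynomially convex, $A$ contains every function holomorphic near $X$. Rational dilation holds on $X$ exactly when every contractive unital representation of $A$ is completely contractive.

A \textit{geodesic} is a holomorphic map $\vp:\D\to\Omega$ with a holomorphic left inverse $\Omega\to\D$. We write $\|y\|_w$ for the Carath\'eodory metric of $\Omega$ at $w$, $B_w$ for its closed unit ball, and $N_w$ for the dual norm.

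\begin{Proposition}\label{basic}
(i) A locally uniform limit $\vp$ of discs in $\Omega$ with $\vp(0)\in\Omega$ is a disc in $\Omega$.

(ii) Any two points of $\Omega$, and any unit tangent vector, lie on a geodesic. Moreover,
\[\|y\|_w=\sup\{|dg(w)y|:g\in A,\ \|g\|<1,\ g(w)=0\}.\]

(iii) Suppose that $\Omega$ contains the ball of radius $r$ about $0$, and let $N_0(\xi)=1$. There are an index $j$ and a holomorphic $h:\D\to\C^2$, with $|h|\le1/r$ and with $h(0)$ as close to $\xi$ as we wish, such that for each $z\in D_j$ the equation
\[\la=h(\la)\cdot z\]
has exactly one root $f(z)\in\D$, counting multiplicity. We have $f\in A$, $\|f\|<1$, $f(0)=0$ and $df(0)=h(0)$.
\end{Proposition}

\pf Let $\vp_n:\D\to D_{j_n}$ converge to $\vp$, where $j_n\to\infty$ and $\vp(0)\in\Omega$. Suppose that a point $x=\vp(\la)$ is not interior to $X$. Choose $x_n\notin D_{j_n}$ tending to $x$, and affine functions $\ell_n$ with no zero in $D_{j_n}$ such that $\ell_n(x_n)=0$ and $\ell_n(\vp(0))=1$. Their coefficients are bounded, so we may assume $\ell_n\to\ell$. By Hurwitz's theorem $\ell\circ\vp$ has no zero, although $\ell(x)=0$. Hence $\vp(\D)\subset\Omega$.

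This proves (i). It also allows us to pass to the limit in the discs of Theorem \ref{lempert} and in their left inverses, which belong to $A$. This gives (ii), and shows that the metrics of the $D_j$ converge to that of $\Omega$.

For (iii), the metric of $D_j$ is smooth, so every functional of dual norm one at $0$ is the differential of one of the left inverses in Theorem \ref{lempert}, with $\vp(0)=0$. Write $\tilde\vp\cdot\vp=\la\theta$, where $\theta$ has no zero in $\overline\D$, and put $h=\tilde\vp/\theta$. For $\zeta\in\T$ the line $h(\zeta)\cdot z=\zeta$ misses $D_j$, so $|h|\le1/r$. \qed

\vspace{0.1in}

A unit vector $y$ at $w$ is \textit{regular} if there is a functional $\xi$ with $N_w(\xi)=\xi(y)=1$ and
\begin{equation}\label{reg}
N_w(\xi+\eta)\le1+\re\eta(y)+O(|\eta|^2)\qquad(\eta\to0).
\end{equation}
By Alexandrov's theorem, the convex function $N_w$ is twice differentiable almost everywhere. So $B_w$ is the closed convex hull of the regular vectors, and every extreme point of $B_w$ is a limit of regular vectors.

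A geodesic is \textit{good} if it is a limit of geodesics $\vp$ with $\vp'(0)$ regular. Thus \textit{every extreme point of every $B_w$ is the initial vector of a good geodesic.}

An \textit{exposed functional} at $w$ is an exposed point of the dual ball. By Straszewicz's theorem, $\|y\|_w$ is the supremum of $|\xi(y)|$ over the exposed functionals $\xi$. We say that $\xi$ \textit{touches} a unit vector $y$ if $|\xi(y)|=1$. When counting vectors or functionals, we identify unimodular multiples.

\section{Dilations along Geodesics}

The result of this section does not assume rational dilation. It says that a dilation which contains the first two Taylor coefficients of a geodesic with regular initial vector contains all of its Szeg\H{o} kernels.

\begin{Theorem}\label{rigid}
Let $\vp$ be a geodesic with $\vp(0)=w$ and $y=\vp'(0)$ regular. Let $\pi$ be a unital $*$-representation of $C(X)$, let $\clh$ be a closed $\pi(A)$-invariant subspace, and let $u,v\in\clh$ be orthonormal vectors such that
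\begin{equation}\label{jet}
\begin{split}
\langle\pi(g)x,u\rangle&=g(w)\langle x,u\rangle,\\
\langle\pi(g)x,v\rangle&=g(w)\langle x,v\rangle+(dg(w)y)\langle x,u\rangle
\end{split}
\end{equation}
for $g\in A$ and $x\in\clh$. Then for each $a\in\D$ there is a vector $e\in\overline{\pi(A)u}$ with $\langle u,e\rangle=1$, $\|e\|^2=(1-|a|^2)^{-1}$ and
\[\langle\pi(g)x,e\rangle=g(\vp(a))\langle x,e\rangle\qquad(g\in A,\ x\in\clh).\]
\end{Theorem}

\pf Choose affine coordinates in which $w=0$, $y=(1,0)$ and the functional in (\ref{reg}) is $(1,0)$. Identify the $C(X)$-cyclic subspace of $u$ with $L^2(\mu)$, so that $u=1$. Let $H^2(\mu)$ be the closure of $A$, and let $\clm\supset H^2(\mu)$ be the closure of the projection of $\clh$ to $L^2(\mu)$. Both subspaces are $A$-invariant.

\vspace{0.05in}
\noindent\textit{Step 1. Two variations.} Let $\kappa\in\{1,i\}$ and $\delta_n\downarrow0$. By (\ref{reg}) and Proposition \ref{basic}(iii), there are uniformly bounded $h_n$, and $f_n\in A$ with $\|f_n\|<1$, such that
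\[f_n=h_n(f_n)\cdot z,\qquad h_n(0)=(1,\kappa\delta_n)+O(\delta_n^2).\]
By (\ref{jet}), $\langle f_n,v\rangle=1+O(\delta_n^2)$, so $\|f_n-v\|_2=O(\delta_n)$. Therefore $v$ is a function $f\in H^2(\mu)$ with $|f|=1$ almost everywhere. Multiplication by $f$ preserves $H^2(\mu)$ and $\clm$. The identities (\ref{jet}) hold for $x\in\clm$, and $\langle fx,1\rangle=0$ for such $x$.

Put $\psi_n=(f_n-f)/\delta_n$. After passing to a subsequence, $\psi_n\to\psi^\kappa$ weakly in $H^2(\mu)$ and $h_n\to h^\kappa$ locally uniformly. We have $\re\bar f\psi_n\le0$, $\langle\psi_n,f\rangle=O(\delta_n)$ and $\langle\psi_n,1\rangle=0$. Hence $\bar f\psi^\kappa$ is purely imaginary and $\psi^\kappa\perp1,f$. For $g\in A$, (\ref{jet}) now gives
\[\langle\psi^\kappa,fg\rangle=-\overline{\langle g\psi^\kappa,f\rangle}=0.\]
Thus
\begin{equation}\label{perp}
\psi^\kappa\perp fH^2(\mu).
\end{equation}

For $\la\in\D$ write $h_n(t)=h_n(\la)+(t-\la)h_n'(\la)+(t-\la)^2R_n(t)$. The functions $R_n$ are bounded on $\D$, uniformly in $n$ and locally uniformly in $\la$. Substitute $t=f_n$. For $x\in\clm$ we obtain
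\begin{equation}\label{exp}
\big[h_n(\la)\cdot z-\la+\delta_n\psi_n\,(h_n'(\la)\cdot z-1)+\delta_n^2\psi_n^2\,R_n(f_n)\cdot z\big]x\in(f-\la)\clm.
\end{equation}
The same holds with $H^2(\mu)$ in place of $\clm$. The functions $\delta_n|\psi_n|^2$ are bounded in $L^2(\mu)$ and tend to $0$ in $L^1(\mu)$, so they tend weakly to $0$ in $L^2(\mu)$.

For $x\in\clm$ define
\[\widehat x(\la)=\int\frac{x}{1-\la\bar f}\,d\mu,\qquad\omega_x=(\widehat{z_1x},\widehat{z_2x})-\widehat x\,\vp.\]
Since $\widehat{fx}=\la\widehat x$, the functional $x\mapsto\widehat x(\la)$ annihilates $(f-\la)\clm$. Our aim is to show that $\omega_x=0$.

By the Schwarz--Pick lemma, $f_n\circ\vp=\la+O(\delta_n^2)$ locally uniformly. Hence
\begin{equation}\label{geo}
h_n(\la)\cdot\vp(\la)=\la+O(\delta_n^2).
\end{equation}
Letting $n\to\infty$ in (\ref{exp}) and (\ref{geo}) gives $h^\kappa\cdot\vp=\la$ and $h^\kappa\cdot\omega_x=0$. If $h^1\ne h^i$, the first identity shows that $\det(h^1,h^i)\not\equiv0$, and then $\omega_x=0$. In Steps 2 and 3 we may therefore assume that $h^1=h^i=h$.

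\vspace{0.05in}
\noindent\textit{Step 2. The variations $\psi^\kappa$ vanish.} Let $\mathcal E=H^2(\mu)/fH^2(\mu)$, and write $[x]$ for the class of $x$. By (\ref{exp}) at $\la=0$, the function $z_1$ acts as zero on $\mathcal E$. Now take $x=1$ and $\la=0$ in (\ref{exp}), divide by $\delta_n$ and pass to the weak limit. With $c=h_2'(0)$ we get
\begin{equation}\label{first}
(1-cz_2)[\psi^\kappa]=\kappa[z_2].
\end{equation}

We claim that $1-cz_2$ is injective on $\mathcal E$. If $[x]\ne0$ lies in its kernel, then $[x]$ is a joint eigenvector with eigenvalue $x_0=(0,1/c)$, and $x_0\in X$. Let $x_n$ be the solution of $h_n(0)\cdot x_n=0$, $h_n'(0)\cdot x_n=1$. Then $x_n\to x_0$. The equation $\la=h_n(\la)\cdot x_n$ has a double root, so $x_n$ lies outside the domain $D_j$ associated with $h_n$.

Choose an affine function $\ell_n$ with no zero in that domain, $\ell_n(0)=1$ and $\ell_n(x_n)=0$. These functions have bounded coefficients, and $\ell_n(x_0)\to0$. If $t_n\downarrow0$ slowly enough, the functions $g_n=\ell_n^{t_n}\in A$ satisfy
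\[g_n(x_0)\to0,\qquad\|g_n\|\le1+o(1),\qquad\int g_n\,d\mu=g_n(0)=1.\]
The last two conditions give $g_n\to1$ boundedly in measure. So $[x]=\lim[g_nx]=\lim g_n(x_0)[x]=0$, which proves the claim.

By (\ref{first}), $[\psi^i]=i[\psi^1]$, and by (\ref{perp}), $\psi^i=i\psi^1$. Both $\bar f\psi^1$ and $\bar f\psi^i$ are purely imaginary, so $\psi^1=0$.

\vspace{0.05in}
\noindent\textit{Step 3.} Take $\kappa=1$. Since $\psi_n$ and $\delta_n|\psi_n|^2$ tend weakly to $0$, (\ref{exp}) and (\ref{geo}) give $h_n\cdot\omega_x=o(\delta_n)$ locally uniformly. Together with $h\cdot\omega_x=0$, this yields
\[\det(h,h_n)\,\omega_x=o(\delta_n).\]
If $\omega_x\not\equiv0$, the maximum principle on a circle free of zeros of $\omega_x$ gives $\det(h,h_n)(0)=o(\delta_n)$. But this determinant equals $\delta_n+O(\delta_n^2)$. Hence $\omega_x=0$.

\vspace{0.05in}
In either case $\omega_x=0$ for all $x\in\clm$. So $\widehat{gx}=(g\circ\vp)\,\widehat x$ for polynomials $g$, and hence for all $g\in A$. The powers of $f$ are orthonormal, and $e=(1-\bar af)^{-1}$ has the required properties. \qed

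\section{Extremal Functions of Degree Two}

Let $\Psi$ be the set of holomorphic functions $f:\Omega\to\D$ such that $f\circ\vp$ is a Blaschke product of degree at most two for every good geodesic $\vp$. This set is closed under locally uniform limits with values in $\D$.

\begin{Theorem}\label{two}
Suppose that every contractive unital representation of $A$ on a finite dimensional Hilbert space is completely contractive. Then for each $w\in\Omega$ and each unit vector $y$ at $w$ there is $f\in\Psi$ with $f(w)=0$ and $df(w)y=1$. In particular, every exposed functional at $w$ is $df(w)$ for some $f\in\Psi$ vanishing at $w$.
\end{Theorem}

\pf By compactness it suffices to find an extremal function which has degree at most two on finitely many given geodesics $\vp_1,\dots,\vp_r$ with regular initial vectors. Put $a_i=\vp_i(1/2)$, and let $\mathbb S(\la)=(1-\la/2)^{-1}$ be the Szeg\H{o} kernel at $1/2$.

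For small $\ve>0$, let $\mathcal N$ be the Hilbert space with a basis of unit vectors $m_0,m_1,n_1,\dots,n_r$ which are mutually orthogonal except that $\langle m_1,n_i\rangle=\ve$. For $\gamma>0$ define a representation $\rho_0$ of $A$ on $\mathcal N$ by
\begin{gather*}
\rho_0(g)^*m_0=\overline{g(w)}\,m_0,\qquad\rho_0(g)^*n_i=\overline{g(a_i)}\,n_i,\\
\rho_0(g)^*m_1=\overline{g(w)}\,m_1+\gamma\,\overline{dg(w)y}\,m_0.
\end{gather*}
Let $u_i,v_i,\mathbb S_i$ denote the functions $1,\la,\mathbb S$ in the $i$th of $r$ copies of $H^2(\D)$, and put $k_i=n_i+\mathbb S_i$. The subspace
\[H=\operatorname{span}\{m_0,m_1,k_i,u_i,v_i:1\le i\le r\}\subset\mathcal N\oplus H^2(\D)^r\]
is invariant under $\rho_0(g)^*\oplus\bigoplus_iM_{g\circ\vp_i}^*$. Let $\rho(g)^*$ be the restriction of this operator to $H$. Then $\rho$ is a representation of $A$.

By composing with automorphisms of $\D$, we see that a representation is contractive once it is contractive on
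\[A_0=\{g\in A:\|g\|<1,\ g(w)=0\}.\]
For $g\in A_0$ put
\[\sigma_i(g)=\inf\{\|x\|^2-\|M_{g\circ\vp_i}^*x\|^2:x\in\mathbb S+\operatorname{span}\{1,\la\}\}\ge0.\]
In the basis of $\mathcal N$, the form $\|x\|^2-\|\rho_0(g)^*x\|^2$ has diagonal entries $1$, $1-\gamma^2|dg(w)y|^2$ and $1-|g(a_i)|^2$. Its only other non-zero entries are $\ve$, in the positions $(m_1,n_i)$ and $(n_i,m_1)$. Taking Schur complements, we find that $\|\rho_0(g)\|\le1$ if and only if
\[\Lambda_0(g):=\gamma^2|dg(w)y|^2+\sum_i\frac{\ve^2}{1-|g(a_i)|^2}\le1,\]
and that $\|\rho(g)\|\le1$ if and only if
\[\Lambda(g):=\gamma^2|dg(w)y|^2+\sum_i\frac{\ve^2}{1-|g(a_i)|^2+\sigma_i(g)}\le1.\]
Both sums are $O(\ve^2)$, uniformly on $A_0$. Choose $\gamma$ so that $\sup_{A_0}\Lambda=1$. Then $\gamma\le1$ by Proposition \ref{basic}(ii), and $\rho$ is contractive.

\textit{We claim that $\rho_0$ is contractive as well.} By hypothesis $\rho$ is completely contractive. Arveson's theorem gives a $*$-representation $\pi$ of $C(X)$ and a $\pi(A)$-invariant subspace $\clh\supset H$ such that $(\pi(g)|_\clh)^*$ extends $\rho(g)^*$. Call an eigenvector of all these adjoints a co-eigenvector.

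The pair $u_i,v_i$ satisfies (\ref{jet}) for $\vp_i$. Let $e_i\in\clh_i:=\overline{\pi(A)u_i}$ be the co-eigenvector given by Theorem \ref{rigid} for $a=1/2$. Then $k_i-e_i$ is a co-eigenvector at $a_i$. It is orthogonal to $u_i$, and hence to $\clh_i$.

The vectors $m_0,m_1$, and $k_l,u_l$ for $l\ne i$, span a subspace which is invariant under the adjoints and orthogonal to $u_i$. So they too are orthogonal to $\clh_i$. Finally, for $l\ne i$, the co-eigenvector $e_l\in\clh_l$ is orthogonal to $u_i$, and hence to $\clh_i$.

Since $\|e_i\|=\|\mathbb S\|$, it follows that $m_0,m_1,k_1-e_1,\dots,k_r-e_r$ have the same Gram matrix as $m_0,m_1,n_1,\dots,n_r$. On their span, $(\pi(g)|_\clh)^*$ acts as $\rho_0(g)^*$. This proves the claim.

Thus $\Lambda\le\Lambda_0\le1$ on $A_0$. Take $g_n\in A_0$ with $\Lambda(g_n)\to1$, converging on $\Omega$ to a function $f_\ve$. Then $\sigma_i(g_n)\to0$ for each $i$. So $M^*_{f_\ve\circ\vp_i}$ has norm one on $\operatorname{span}\{1,\la,\mathbb S\}$; that is, a Pick matrix of order three is singular. Hence $f_\ve\circ\vp_i$ is a Blaschke product of degree at most two. Also $|df_\ve(w)y|^2\ge1-O(\ve^2)$. Let $\ve\to0$ and multiply by a unimodular constant. \qed

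\vspace{0.1in}

In Sections 5 and 6 we assume the conclusion of Theorem \ref{two}. Note that if $f(w)=0$ and $df(w)$ touches $\vp'(0)$, where $\vp$ is a geodesic with $\vp(0)=w$, then $f\circ\vp$ is a rotation by the Schwarz lemma.

\section{Pencils of Lines}

For $k\in\C$ put
\[\Phi_k(s,p)=\frac{p-ks}{1-\bar ks}.\]
For $|k|=1/2$ these are, up to rotation, the functions of Agler and Young. We have
\begin{equation}\label{form}
|1-\bar ks|^2-|p-ks|^2=1-|p|^2-2\re\big(\bar k(s-\bar sp)\big).
\end{equation}
At $s=\beta+\bar\beta p$ the right side equals $(1-|p|^2)(1-2\re\bar k\beta)$.

Let $\iota$ be a meromorphic map from $\Omega$ to $\C\Pj^2$ which is locally biholomorphic at $w$, with $\iota(w)\notin\R\Pj^2$. A function $f:\Omega\to\D$ is \textit{linear for $\iota$} if $f=R\circ\iota$, where $R$ is linear fractional and unimodular on $\R\Pj^2$. Its level curves then come from a real pencil of lines.

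Choose projective coordinates $[1:s:p]$ in which $\iota(w)$ is $(s,p)=(0,0)$ and complex conjugation is $[x_0:x_1:x_2]\mapsto[\bar x_2:\bar x_1:\bar x_0]$. A linear function vanishing at $w$ is then a unimodular multiple of some $\Phi_k$, and
\begin{equation}\label{aff}
d\Phi_k(w)=dp-k\,ds.
\end{equation}
Both (\ref{form}) and (\ref{aff}) are affine in $k$.

\begin{Proposition}\label{flat}
Suppose that, at one point $w$, every exposed functional is the differential of a function which vanishes at $w$ and is linear for $\iota$. Then $\Omega$ is biholomorphic to $\D^2$ or to some $G_K$.
\end{Proposition}

\pf Let $E$ be the closure of the set of values $k$ which occur. By (\ref{aff}) it is compact, and $f_k=\Phi_k\circ\iota$ maps $\Omega$ to $\D$ for each $k\in E$.

Given $x\in\Omega$, take a geodesic $\vp$ with $\vp(0)=w$ and $\vp(t)=x$, where $0\le t<1$. Some $df_k(w)$ touches $\vp'(0)$, so $\max_{k\in E}|f_k(x)|=t$. By Proposition \ref{basic}(i), this maximum tends to $1$ as $x\to\partial\Omega$. It vanishes only at $w$.

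If $E$ lies on a line, then (\ref{aff}) shows that it consists of two points $k,l$. The map $(f_k,f_l):\Omega\to\D^2$ is proper, and the fibre over $0$ is the single unramified point $w$. So this map is biholomorphic.

Otherwise, the change of coordinates $[1:s:p]\mapsto[1-\bar k_0s:s:p-k_0s]$, which translates $E$, lets us assume that $0$ is interior to the convex hull of $E$. Put
\[K=\{\beta:2\re\bar k\beta<1\text{ for all }k\in E\}.\]
This is a bounded convex domain, and by (\ref{form})
\[G_K=\{(s,p):|p-ks|<|1-\bar ks|\text{ for all }k\in E\}.\]
Thus $\iota$ maps a dense open set into the bounded set $G_K$, so it is holomorphic. The maximum principle gives $|p|<1$ on $\Omega$. Hence $p-ks$ and $1-\bar ks$ have no common zero there, and $\iota(\Omega)\subset G_K$. As before, $\iota:\Omega\to G_K$ is proper and of degree one. \qed

\begin{Proposition}\label{finite}
If some point $w$ has only finitely many exposed functionals, then $\Omega$ is biholomorphic to $\D^2$ or to some $G_K$.
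\end{Proposition}

\pf Let the functionals be $\xi_i=df_i(w)$, $1\le i\le n$, with $f_i\in\Psi$ and $f_i(w)=0$. Then $\|y\|_w=\max_i|\xi_i(y)|$.

Fix $i$. The set $B_w\cap\{\xi_i=1\}$ is a finite intersection of discs with non-empty interior. So there are an index $j$ and an arc $I\subset\T$ such that, for $\epsilon\in I$, the vector with $\xi_i=1$ and $\xi_j=\epsilon$ satisfies $|\xi_k|<1$ for $k\ne i,j$. These vectors are extreme in $B_w$. In the local coordinates $(z_1,z_2)=(f_i,f_j)$, the corresponding good geodesics are $\la\mapsto(\la,\epsilon\la)$.

Let $k\ne i,j$, and write $f_k=az_1+bz_2+Q(z_1,z_2)+\cdots$ with $Q$ quadratic. Put $t=a+b\epsilon$. Since $f_k\in\Psi$,
\[f_k(\la,\epsilon\la)=\la\,\frac{t+\nu\la}{1+\bar t\nu\la}\qquad(\epsilon\in I),\]
where $\nu=\nu(\epsilon)$ is unimodular. Hence $Q(1,\epsilon)=\nu(1-|t|^2)$ on $I$, and $|Q(1,\epsilon)|^2=(1-|t|^2)^2$ on all of $\T$.

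Now $|a|+|b|>1$ because $\xi_k$ is exposed, while $|t|<1$ on $I$. So $1-|t|^2$ has two distinct zeros on $\T$. The quadratic polynomials $Q(1,\epsilon)$ and $\epsilon(1-|t|^2)$ share these zeros. Therefore $\nu=\eta\epsilon$ for a constant $\eta\in\T$, and
\begin{equation}\label{bi}
f_k=\frac{az_1+bz_2+\eta z_1z_2}{1+\eta(\bar az_2+\bar bz_1)}.
\end{equation}
This defines a pencil of curves of bidegree $(1,1)$ with two distinct base points, both on $\T^2$. It also shows that $f_i$ and $f_k$ generate the field $\C(f_1,\dots,f_n)$. Since $i$ was arbitrary, any two of the functions generate this field.

Keep one pair $(z_1,z_2)=(f_i,f_j)$. Two curves of bidegree $(1,1)$ meet twice, and general level curves of $f_k$ and $f_l$ meet once away from the base points. So any two of the pencils (\ref{bi}) have exactly one base point in common. Consequently, either all of them have a common base point, or there are exactly three of them and their base points form a triangle. Apply M\"obius maps to $z_1$ and $z_2$ which take $\T$ to $\R\cup\{\infty\}$.

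In the first case, which includes $n\le3$, put the common point at $(\infty,\infty)$. Then all $n$ functions are linear for $\iota=[1:z_1:z_2]$, and Proposition \ref{flat} applies.

We show that the second case cannot occur. Put the three base points at $(0,0)$, $(1,1)$ and $(\infty,\infty)$. Up to M\"obius maps, the five functions are then the cross-ratios of the five quadruples taken from $0,1,\infty,z_1,z_2$. At $w$ none of these is real, so we have five points on the sphere, no four of them coplanar. By Radon's theorem, the chord joining two of them crosses the triangle spanned by the other three.

Move the first two points to $0$ and $\infty$. The other three, $x_1,x_2,x_3$, then surround $0$. So at $w$ the three terms on the right of
\[\im\overline{(x_2-x_1)}(x_3-x_1)=\im\bar x_1x_2+\im\bar x_2x_3+\im\bar x_3x_1\]
have the same sign. Four of our functions are M\"obius images of
\[x_2/x_1,\quad x_3/x_2,\quad x_1/x_3,\quad(x_3-x_1)/(x_2-x_1),\]
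and so are linear for $\iota=[x_1:x_2:x_3]$. The identity says that the Hermitian form (\ref{form}) of the fourth function is a positive combination of the forms of the other three. Its parameter $k$ is therefore a convex combination of theirs. By (\ref{aff}) its differential is not exposed, a contradiction. \qed

\section{The Rational Surface of a Domain}

It remains to treat metrics with infinitely many exposed functionals. We use standard facts about projective surfaces \cite{BHPV}. In particular we use the Hodge index inequality $L^2M^2\le(L\cdot M)^2$ for nef classes. We also use that a rational curve $C$ which moves in a family of rational curves of dimension at least two is nef and satisfies
\begin{equation}\label{free}
-K_S\cdot C\ge3,\qquad C^2\ge1;
\end{equation}
see \cite[II.3]{Ko}. The second inequality follows from the first by adjunction.

\begin{Lemma}\label{dep}
Any three functions in $\Psi$ are algebraically dependent.
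\end{Lemma}

\pf Fix $w_0$ and two independent exposed points $y,y'$ of $B_{w_0}$. The metric is continuous, so for $w$ near $w_0$ the ball $B_w$ has extreme points near $y$ and near $y'$. Through each such $w$ we get good geodesics of two kinds, with initial vectors near $y$ and near $y'$. Geodesics are uniformly bounded maps. Hence, if the neighbourhoods are small enough, every germ of the first kind crosses every germ of the second kind transversally near $w_0$.

Let $P$ be a polynomial of degree at most $d$ in each of three variables. On a good geodesic, $P(f_1,f_2,f_3)$ is a polynomial of degree at most $6d$ divided by a fixed denominator. Choose $6d+1$ distinct germs of the first kind. For large $d$ we have $(d+1)^3>(6d+1)^2$, so some $P\ne0$ makes $P(f_1,f_2,f_3)$ vanish on all of them. On a geodesic of the second kind this function has more than $6d$ zeros, counting multiplicity, so it vanishes there. Thus it vanishes near $w_0$. \qed

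\vspace{0.1in}

Fix $f_1,f_2\in\Psi$ with independent differentials. Consider a field generated by these and finitely many other members of $\Psi$. It is the function field of the Zariski closure of the image of $\Omega$ in a product of projective lines. Each good geodesic maps into a rational curve which is invariant under reflection in $\T$ in all coordinates. Since good geodesics cover $\Omega$, this reflection is a real structure on the surface.

Let $S$ be a smooth real projective model on which the generators are morphisms. The meromorphic map from $\Omega$ to $S$ is locally biholomorphic on a dense open set $\Omega^\circ$, and its values there are not real. We use the same letter for a point of $\Omega^\circ$ and its image. A good geodesic which meets $\Omega^\circ$ determines a real rational curve in $S$, which we call a \textit{good curve}.

The rational curves of $S$ form countably many irreducible families. The real members of a family of dimension at most one sweep out a set of real dimension at most three. So \textit{outside a meagre subset of $\Omega$, every good curve through the point satisfies (\ref{free}).}

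Let $C$ be such a curve, and let $F,F'$ be the fibre classes of two generators. Then $F\cdot C\le2$ and $F'\cdot C\le2$, so
\begin{equation}\label{bound}
2\,F\cdot F'\le(F+F')^2\,C^2\le16.
\end{equation}
In particular the field has degree at most $8$ over $\C(f_1,f_2)$. It follows that all of $\Psi$ generates a finite extension of $\C(f_1,f_2)$. From now on $S$ is a model of this field.

The surface $S$ is rational, since it contains a rational curve of positive self-intersection. Every $f\in\Psi$ defines a real pencil on $S$, which we take without fixed components. Every good geodesic has a left inverse in $\Psi$, so it parametrizes its good curve birationally. Thus each $f\in\Psi$ has degree at most two on each good curve, and good geodesics with different tangent lines at a point of $\Omega^\circ$ give different curves.

Let $\Psi_0$ be the set of pencils of those $f\in\Psi$ which have degree one on some good curve. Distinct exposed functionals at a point of $\Omega^\circ$ give distinct members of $\Psi_0$.

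\begin{Lemma}\label{models}
There are finitely many real birational maps from $S$ onto the plane or onto quadrics in $\C\Pj^3$ with the following properties.

(i) All but finitely many members of $\Psi_0$ are pencils of hyperplane sections, without fixed components, in one of these models.

(ii) For $w$ outside a meagre set, every good curve through $w$ is a line or a conic in each plane model, and a conic in each quadric model.
\end{Lemma}

\pf By (\ref{bound}), the nef classes of the pencils in $\Psi_0$ have bounded intersection with the nef and big class $F_1+F_2$. So only finitely many classes $L$ occur. If $L^2=0$, the class contains only one member of $\Psi_0$, because a fibration with a section has connected fibres.

Suppose that $L^2>0$ and that the class does not contain infinitely many members of $\Psi_0$ with pairwise disjoint base loci. Then a finite, conjugation-invariant set meets all their base loci. Blow it up. The pencils now fall into finitely many classes, each of smaller self-intersection. Repeating this, we arrive at finitely many classes $L$, on blow-ups of $S$, which together contain all but finitely many members of $\Psi_0$, and each of which contains a sequence of such pencils with pairwise disjoint base loci.

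Fix such a class. The system $|L|$ has no base point. A good curve with $L\cdot C>2$ must meet every base locus in the sequence. It therefore contains infinitely many points of a fixed countable set, and there are only countably many such curves. So for $w$ outside a meagre set, all good curves through $w$ satisfy (\ref{free}) and $L\cdot C\le2$.

Take two of these curves, $C\ne C'$. They meet at $w$ and at $\bar w$, so $(C+C')^2\ge6$. The Hodge inequality gives $6L^2\le16$, so $L^2$ is $1$ or $2$. Also $(K_S+L)\cdot C<0$ and $C$ is nef, so $K_S+L$ is not effective. Hence the general member of $|L|$ has genus zero, and $h^0(L)=L^2+2$. Thus $|L|$ maps the surface birationally onto the plane or onto a quadric. The lines of a quadric move only in one-dimensional families, so they do not satisfy (\ref{free}). \qed

\vspace{0.1in}

We shall use the following remark. Projection of a real conic from a real point $k$ of its plane has degree one if $k$ is on the conic, and degree two otherwise. A Blaschke product has no critical point on $\T$. So \textit{if the conic is a good curve and the projection is a member of $\Psi$, then $k$ lies on or inside the conic.}

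\begin{Lemma}\label{pair}
For $w$ outside a meagre set, no two independent extreme points of $B_w$ are both touched by infinitely many of the same exposed functionals.
\end{Lemma}

\pf Suppose that two such points exist, and let $C,C'$ be good curves tangent to them. Infinitely many pencils have degree one on both curves, and we may assume that they are hyperplane pencils in one of the models of Lemma \ref{models}. We show that $C$ or $C'$ then belongs to a countable set of curves which does not depend on $w$.

Suppose the model is a plane. Only one real line passes through $w$, so we may assume that $C$ is a conic. It contains the base points of all these pencils. By the remark, each base point imposes a linear inequality on the equations of the good conics near $C$, with equality at $C$. Five base points give five independent inequalities in the five-dimensional space of conics.

Suppose the model is a quadric. The conics $C,C'$ meet only at $w$ and $\bar w$. The axis of each pencil therefore joins a real point of $C$ to a different real point of $C'$. It is not contained in the quadric, so it crosses the quadric transversally at both points, and it lies in neither plane. Infinitely many such points lie on one of the conics, say on $C$. If $P$ is one of them, a plane near that of $C$ meets the axis inside or outside its conic according to the side of the plane on which $P$ lies. So three such points impose three independent linear inequalities on the planes of the good conics near $C$.

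In both cases, in an affine chart of the parameter space, the good conics near $C$ lie in a simplicial cone with vertex $C$. Then $C$ is the unique minimizer of some rational linear function among the good conics in some rational ball. There are only countably many such curves. \qed

\begin{Theorem}\label{infinite}
Suppose that every point of $\Omega$ has infinitely many exposed functionals. Then the hypothesis of Proposition \ref{flat} holds at some point.
\end{Theorem}

\pf Choose $w$ outside the meagre sets above, and such that the maps to all the models are locally biholomorphic at $w$.

\textit{We first show that no model is a quadric.} Suppose that one is, and let $\mathbf Q$ be its real quadratic form. Write $w=[a+ib]$ with $a,b$ real. A smooth conic passes through $w$ and $\bar w$, so we can normalize to have $\mathbf Q(a)=\mathbf Q(b)=1$ and $a\perp b$. Let $E=\{a,b\}^\perp\subset\R^4$ and $q=-\mathbf Q|_E$. Up to rotation, the good geodesics starting at $w$ have the form
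\[\la\mapsto[(a+ib)+2\la s+\la^2(a-ib)],\qquad s\in E,\quad q(s)=1.\]
Identifying the tangent space with $E\otimes\C$, we see that $B_w$ is the absolutely convex hull of a compact symmetric subset $\Sigma$ of the curve $q=1$.

If $q$ is not positive definite, a point of one branch of this curve which lies between two others is in their absolutely convex hull. So $B_w$ is the absolutely convex hull of two vectors. These are both touched by a circle of exposed functionals, contrary to Lemma \ref{pair}.

If $q$ is positive definite and $\Sigma$ is the whole ellipse, then $B_w$ is a bidisc, which has only two exposed functionals.

In the remaining case $\Sigma$ has a gap. So there are independent $s_0,s_1\in\Sigma$ such that every $s=\alpha s_0+\beta s_1\in\Sigma$ has $\alpha\beta\ge0$. They are extreme in $B_w$, because they are extreme in the bidisc just mentioned. For $\epsilon\in\T$ define $\xi$ by $\xi(s_0)=1$ and $\xi(s_1)=\epsilon$. Then
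\[|\xi(s)|^2-q(s)=2\alpha\beta\,\big(\re\epsilon-q(s_0,s_1)\big).\]
As $q(s_0,s_1)>-1$, an arc of these functionals lies in the dual ball. Each is exposed, by $s_0+\bar\epsilon s_1$. This again contradicts Lemma \ref{pair}.

So all the models are planes. In one of them, infinitely many exposed functionals $\xi_n$ at $w$ come from pencils of lines, with distinct real base points $k_n$. \textit{We claim that every exposed functional at $w$ comes from a pencil of lines in this plane.}

Suppose instead that one comes from a pencil $f\in\Psi_0$ of degree $d\ge2$. Its base points have multiplicity at most $d-1$. Indeed, otherwise $f$ would be a function of degree $d$ of a pencil of lines, and could not have degree one on any curve. Since $f$ has degree at most two on a good conic, the multiplicities of the base points on that conic, infinitely near ones included, add up to at least $2d-2>d-1$. So each good conic through $w$ passes through two base points of $f$, as well as through $w$ and $\bar w$. Thus these conics lie in finitely many pencils.

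Take the real line through $w$ as the line at infinity. In suitable affine coordinates, the real conics through $w$ are circles $|x|^2+\cdots=0$, and a pencil of them is an affine line in the space of such equations. By the remark, each $k_n$ lies on or inside every good circle. If a good circle lies strictly between two others in its pencil, it can therefore contain $k_n$ only when $k_n$ is a base point of that pencil. Discard these finitely many $n$. Only finitely many good circles through $w$ contain any of the remaining $k_n$.

If $\xi_n$ touches an extreme point of $B_w$, the corresponding good curve is the real line through $w$ or a circle through $k_n$. So the remaining $\xi_n$ touch only finitely many extreme points in all.

Now $\xi_n$ is exposed by a unit vector $y$, which is a convex combination of extreme points touched by $\xi_n$. Either $y$ is itself extreme, and then it determines $\xi_n$, or $\xi_n$ touches two independent extreme points. Hence some pair of extreme points is touched by infinitely many $\xi_n$. This contradicts Lemma \ref{pair} and proves the claim. \qed

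\section{The Classification}

We first check that the sets $\Gamma_K$ belong to our class and have the dilation property. Let $K^\circ$ be the set of $k\in\C$ such that $2\re\bar k\beta<1$ for all $\beta\in\overline K$. It is a neighbourhood of $0$. We claim that
\begin{equation}\label{closure}
\Gamma_K=\{(s,p):|p-ks|\le|1-\bar ks|\ne0\text{ for all }k\in K^\circ\}.
\end{equation}
On $\Gamma_K$ the inequality follows from (\ref{form}). If $1-\bar ks=0$ at a point $(\beta+\bar\beta p,p)$ of $\Gamma_K$, then $p=ks$, and so $1=\bar ks=2\re\bar k\beta$, which is impossible.

Conversely, a point of the right side with $|p|<1$ lies in $\Gamma_K$ by (\ref{form}). If $|p|=1$, then (\ref{form}) gives $s=\bar sp$. When $s\ne0$ we have $1/\bar s\notin K^\circ$, so $2\re(\beta/s)=1$ for some $\beta\in\overline K$. This says that $s=\beta+\bar\beta p$.

\begin{Proposition}\label{member}
$\Gamma_K$ is a Lempert compactum.
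\end{Proposition}

\pf For $Y\subset\C^2$ let $Y^*$ be the set of $(a,b)$ such that the line $as+bp=1$ misses $Y$. By (\ref{closure}), each point outside $\Gamma_K$ lies on a level line of some $\Phi_k$ which misses $\Gamma_K$. So $\Gamma_K^{**}=\Gamma_K$. If $D\ni0$ is strongly linearly convex, then so is $(\overline D)^*$ \cite[\S2.5]{APS}. It therefore suffices to exhaust $\Gamma_K^*$ by strongly linearly convex domains.

A pair $(a,b)$ lies in $\Gamma_K^*$ when $|a\bar\beta+b|<|1-a\beta|$ for all $\beta\in\overline K$. Thus
\[\Gamma_K^*=\{|b|^2+\gamma(a+\bar ab)<1\},\qquad\gamma(t)=\max_{\beta\in\overline K}2\re\beta t.\]
This is the bounded domain $\{(\alpha-\bar\alpha b,b):\gamma(\alpha)<1,\ |b|<1\}$. Let $\gamma_\ve\ge\gamma$ be the convolution of $\gamma$ with a narrow Gaussian. Let $D$ be the component containing $0$ of
\[\{|b|^2+\ve|a|^2+\gamma_\ve(a+\bar ab)<c\},\]
where $c<1$ is a regular value. As $\ve\to0$ and $c\to1$, these domains exhaust $\Gamma_K^*$.

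At a boundary point of $D$, replace $\gamma_\ve$ by its tangent plane $2\re\beta t+e$. Here $\beta\in\overline K$, so $e\ge0$. We obtain a domain which contains $D$ and is tangent to it at that point, namely
\[|a\bar\beta+b|^2+\ve|a|^2+(1-c+e)<|1-a\beta|^2.\]
This is a projective image of the ball. Hence $D$ is strongly linearly convex. \qed

\vspace{0.1in}

The next proof is the one given for $\Gamma$ in \cite{BPR,S}, with the disc replaced by $K$.

\begin{Proposition}\label{suff}
Rational dilation holds on $\Gamma_K$.
\end{Proposition}

\pf Let $\Gamma_K$ be a spectral set for $(S,P)$, and put $D_*=(I-PP^*)^{1/2}$. By (\ref{closure}), $\Phi_k(S,P)$ is a contraction for $k\in K^\circ$. As in (\ref{form}), this says that
\begin{equation}\label{op}
2\re\big(\bar k(S-PS^*)\big)\le D_*^2\qquad(k\in K^\circ).
\end{equation}
Hence $S-PS^*=D_*FD_*$ for an operator $F$ on $\mathcal D=\overline{\operatorname{ran}}\,D_*$ whose numerical range lies in $\overline K$. We have
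\[D_*S^*=F^*D_*+FD_*P^*,\]
as one checks by multiplying on the left by $D_*$. So the map $x\mapsto\sum_nz^nD_*P^{*n}x$ into $H^2_{\mathcal D}(\D)$ intertwines $(S^*,P^*)$ with the adjoints of $(M_{F+F^*z},M_z)$. The latter pair extends to a commuting normal pair on $L^2_{\mathcal D}(\T)$. Its spectrum lies in $\Gamma_K\cap\{|p|=1\}$, because the numerical range of $F+F^*\zeta$ lies in $\{\beta+\bar\beta\zeta:\beta\in\overline K\}$.

Next, complete the original space in the seminorm $\lim_n\|P^{*n}x\|$. There $P^*$ induces an isometry, and $g(S,P)^*$ induces an operator of norm at most $\sup_{\Gamma_K}|g|$ for each polynomial $g$. These operators extend, with the same bounds, to the space of the minimal unitary extension of the isometry. Taking adjoints, we get a pair $(S_u,P_u)$ with $\Gamma_K$ as a spectral set and $P_u$ unitary. By (\ref{op}), $S_u=P_uS_u^*$, so this pair is normal.

The direct sum of the two intertwining maps is an isometry. Thus $(S,P)$ has a normal dilation with spectrum in $\partial\Gamma_K$. \qed

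\vspace{0.1in}

We can now state and prove the main result.

\begin{Theorem}\label{main}
Let $X\subset\C^2$ be a Lempert compactum on which rational dilation holds. (It is enough that it hold for pairs of matrices.) Then every component of the interior of $X$ is biholomorphic to $\D^2$ or to $G_K$ for some bounded convex domain $K\subset\C$ containing $0$.

Conversely, the closure of each of these domains is a Lempert compactum on which rational dilation holds.
\end{Theorem}

\pf Let $\Omega$ be a component. The conclusion of Theorem \ref{two} holds for $\Omega$. If some point has finitely many exposed functionals, apply Proposition \ref{finite}. If not, apply Theorem \ref{infinite} and Proposition \ref{flat}. The converse follows from And\^o's theorem and Propositions \ref{member} and \ref{suff}. \qed

\section{Concluding Remarks}

\noindent\textsf{(I) Functional models:}

The model theory of $\Gamma$-contractions in \cite{AY2,BPR,S} reduces a commuting pair to one contraction and one operator with restricted numerical range. Theorem \ref{main} shows that this is not a special feature of $\Gamma$. Among Lempert compacta, and up to a holomorphic change of variables in the interior, every instance of rational dilation other than And\^o's is of this kind. The only freedom is the convex set which contains the numerical range.

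\vspace{0.1in}

\noindent\textsf{(II) The hypothesis on $X$:}

Theorem \ref{main} determines the interior of $X$. It does not say which boundary behaviour is compatible with rational dilation for a given interior.

Linear convexity was used only to supply geodesics and to prove Theorem \ref{rigid}. By duality, deciding whether every $\C$-convex compact set with interior is a Lempert compactum amounts to the exhaustion problem for $\C$-convex domains discussed in \cite{PZ,E}. Beyond $\C$-convexity geodesics need not exist, and we have no proof in that generality.

\vspace{0.05in}
\noindent\textsf{Problem:} Let $X\subset\C^2$ be any polynomially convex compact set on which rational dilation holds. Must every component of its interior be biholomorphic to $\D^2$ or to some $G_K$?

\end{document}
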